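# Liouville subdomains of cotangent bundles, Viterbo functoriality and the Weinstein conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $U$ be a Liouville subdomain of the cotangent bundle of a closed connected manifold $M$. We show that, with coefficients in $\mathbb F_2$, either the symplectic cohomology of $U$ vanishes, or the Viterbo restriction map $\mathit{SH}^*(T^*M)\to \mathit{SH}^*(U)$ is an isomorphism. There is no assumption on $\pi_1(M)$, and $U$ need not be Weinstein. It follows that the Weinstein conjecture holds for hypersurfaces of restricted contact type in every cotangent bundle. This includes cotangent bundles of aspherical manifolds, which have no cyclic dilation. It also follows that a contractible Liouville domain with non-zero symplectic cohomology embeds in no cotangent bundle of the same dimension.

## 1 Introduction

### 1.1 Closed characteristics in cotangent bundles

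Let $M$ be a manifold of dimension $n\geq1$, and let $\lambda=p\,dq$ be the canonical 1-form on $T^*M$. A closed hypersurface $\Sigma\subset T^*M$ has *contact type* if it carries a contact form $\alpha$ with $d\alpha=d\lambda|_\Sigma$. It has *restricted contact type* if $\alpha$ can be chosen to extend to a primitive of $d\lambda$ on $T^*M$. The Weinstein conjecture predicts that $\Sigma$ has a closed characteristic, that is, a closed Reeb orbit of $\alpha$.

Viterbo [V1] proved this for $M=\mathbb R^n$. For closed $M$ there are two classical results.

**Theorem 1** (Hofer–Viterbo [HV], Viterbo [V2, V3]). *Let $M$ be closed and connected. A connected contact type hypersurface in $T^\ast M$ has a closed characteristic if it encloses the zero section, or if $M$ is simply connected.*

Later work covers all contact type hypersurfaces under other conditions on $M$:

- $M$ has a circle action with non-contractible orbits (Irie [Ir]);
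- the Hurewicz map $\pi_2(M)\to H_2(M;\mathbb Z)$ is non-zero (Albers–Frauenfelder–Oancea [AFO]);
- $M$ is rationally inessential (Frauenfelder–Pajitnov [FP]);
- $n=2$ (Taubes [Tau]).

A hyperbolic manifold of dimension at least three satisfies none of these. As far as we know, the conjecture has remained open for such $M$ even for hypersurfaces of restricted contact type. We prove that case for every $M$ (Corollary 3).

### 1.2 Cyclic dilations and Viterbo functoriality

From now on $M$ is closed and connected unless stated otherwise. A *Liouville subdomain* of $T^*M$ is a compact codimension zero submanifold $U$ such that, for some $f\in C_c^\infty(T^*M)$, the Liouville vector field of
$$\theta=\lambda+df$$
points strictly outwards along $\partial U$. We allow $U$ to be disconnected. Viterbo [V3] associates with $U$ a unital restriction map
$$\rho_U:\mathit{SH}^*(T^*M)\longrightarrow \mathit{SH}^*(U).\tag{1.1}$$
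Over $\mathbb F_2$ its source is $H_{n-*}(\mathcal LM)$, the homology of the free loop space [V4, AS].

If $\partial U$ has no closed characteristic, then $\mathit{SH}^*(U)\cong H^*(U)$. The usual way to reach a contradiction is to find a relation which kills the unit in the ambient manifold, and to transport it along (1.1). A general relation of this kind is a *cyclic dilation* [Li, Zh], which says that the unit vanishes in $S^1$-equivariant symplectic cohomology. Li [Li] transports it even to neighbourhoods of non-exact Lagrangian submanifolds, and so proves Audin's conjecture in Liouville manifolds with cyclic dilations. However, $T^*M$ has no cyclic dilation when $M$ is aspherical [Li, §1.2]. In this case one has to understand the map (1.1) itself.

Something is known when $U$ has more structure. If $U$ is a neighbourhood of a closed exact Lagrangian $L$, then $L\to M$ is a homotopy equivalence, by Fukaya–Seidel–Smith [FSS], Nadler [Na], Abouzaid [Ab] and Kragh [Kr]. If $U$ is Weinstein, restriction of wrapped Fukaya categories is a homological epimorphism [GPS, Sy]. Lazarev–Sylvan [LS] show that, for $M$ simply connected and spin, passing to a Weinstein subdomain either inverts a set of primes or kills the category.

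These results suggest the following heuristic. The wrapped category of $T^*M$ is a category of local systems on $M$. Restriction to $U$ should be a localization which commutes with tensor products by local systems. Over a field, the only such localizations are zero and the identity. The use of local systems of infinite rank in this setting goes back to [Ab].

For a general $U$ no generating set of Lagrangians is known, and the cotangent fibres need not meet $\partial U$ in Legendrian submanifolds. We therefore work with the microlocal projectors of Tamarkin [Tam], Chiu [Ch], Kuo [Ku] and Kuo–Shende–Zhang [KSZ]. Our main observation is that the projector of a Liouville subdomain becomes constant at large action, and that its value there is again a projector.

### 1.3 New results

All coefficients are in $\mathbb K=\mathbb F_2$.

**Theorem 2.** *Let $M$ be a closed connected manifold and $U\subset T^\ast M$ a Liouville subdomain. Then either $\mathit{SH}^\ast(U)=0$, or $\rho_U$ is an isomorphism.*

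Both cases occur, for instance for a small ball and for a disc cotangent bundle.

Call a contact type hypersurface *weakly exact* if $\alpha$ can be chosen so that $\alpha-\lambda|_\Sigma$ integrates to zero over every loop in $\Sigma$ which is contractible in $T^*M$. This holds if $\Sigma$ has restricted contact type, if $H^1(\Sigma;\mathbb R)=0$, or if $\pi_1(\Sigma)\to\pi_1(M)$ is injective.

**Corollary 3.** *Let $M$ be any manifold. Every closed weakly exact hypersurface of contact type in $T^\ast M$ has a closed characteristic. In particular, this holds for every hypersurface of restricted contact type.*

One can also locate the orbits. Fix a metric on $M$ and let $D_R^*M=\{|p|\le R\}$. For a free homotopy class $\gamma$ of loops in $M$, let $\ell(\gamma)$ be its minimal length.

**Corollary 4.** *Let $U\subset D^\ast_RM$ be a Liouville subdomain.*

1. *If $\mathit{SH}^\ast(U)=0$, then $\partial U$ has a closed Reeb orbit which is contractible in $U$.*
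2. *Otherwise, every non-trivial free homotopy class $\gamma$ in $M$ is represented by a closed Reeb orbit of $\partial U$ of period at most $R\,\ell(\gamma)$.*

Thus a boundary without contractible orbits has orbits in all non-trivial classes. For domains containing the zero section, compare Weber [We].

The next corollary extends basic properties of closed exact Lagrangians to subdomains. It also decides which subdomains have a cyclic dilation.

**Corollary 5.** *Let $U\subset T^\ast M$ be a Liouville subdomain with $\mathit{SH}^\ast(U)\ne0$.*

1. *The map $H^\ast(M)\to H^\ast(U)$ is injective.*
2. *Exactly one component $U_0$ of $U$ has non-zero symplectic cohomology, and $\pi_1(U_0)\to\pi_1(M)$ is surjective.*
3. *$U$ has a cyclic dilation over $\mathbb K$ if and only if $T^\ast M$ does.*

**Corollary 6.** *Let $V$ be a Liouville domain of dimension $2n$ with $H^1(V;\mathbb R)=0$, $H^n(V;\mathbb K)=0$ and $\mathit{SH}^\ast(V)\neq0$. Then $V$ has no symplectic embedding into the cotangent bundle of any $n$-manifold.*

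This applies to McLean's exotic Stein structures on $\mathbb R^{2n}$ with non-zero symplectic cohomology [Mc].

We do not settle the Weinstein conjecture for hypersurfaces which are not weakly exact; see Section 5.1.

Section 2 deduces the corollaries from Theorem 2. Section 3 states the results on sheaves and Floer cohomology that we use. Section 4 studies projectors at large action and proves Theorem 2. Section 5 discusses the hypotheses.

## 2 Proof of the corollaries

We use the following standard facts [V3, CO, AS, We].

- The map $\rho_U$ commutes with the maps from ordinary cohomology. It preserves the splitting by free homotopy classes in $M$. If $U\subset \operatorname{int}D^*_RM$, it preserves the filtration by period.
- The map $H^*(M)\to \mathit{SH}^*(T^*M)$ corresponds to the inclusion of constant loops, so it is injective.
- For $\mu>R\,\ell(\gamma)$, the class of a point in the component $\mathcal L_\gamma M$ comes from the part of $\mathit{SH}^*(D_R^*M)$ of period less than $\mu$.

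*Proof of Corollary 4.* If no closed Reeb orbit is contractible in $U$, then $H^*(U)$ is a summand of $\mathit{SH}^*(U)$. This proves (1).

In case (2), the point class of $\mathcal L_\gamma M$ has non-zero image under $\rho_U$, by Theorem 2. Hence for every $\mu>R\,\ell(\gamma)$ there is a closed Reeb orbit in the class $\gamma$ of period less than $\mu$. Let $\mu$ decrease to $R\,\ell(\gamma)$ and apply the Arzelà–Ascoli theorem. ∎

*Proof of Corollary 3.* We may assume that $\Sigma$ and $M$ are connected. The case $n=1$ is trivial, so let $n\ge2$.

Let $\Gamma$ be the image of $\pi_1(\Sigma)$ in $\pi_1(M)$, and let $M_\Gamma$ be the corresponding cover. Then $\Sigma$ lifts to $T^*M_\Gamma$. By weak exactness, the period homomorphism of $\alpha-\lambda|_\Sigma$ factors through $\Gamma=\pi_1(M_\Gamma)$. So this form is cohomologous to the pullback of a closed 1-form $\beta$ on $M_\Gamma$. After translating $\Sigma$ fibrewise by $\beta$, we may assume that $\alpha-\lambda|_\Sigma$ is exact.

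If $M_\Gamma$ is not closed, choose a compact connected domain whose interior contains the projection of $\Sigma$, and replace $M_\Gamma$ by the double of that domain. We are reduced to the case where $M$ is closed and $\alpha=(\lambda+df)|_\Sigma$ with $f$ compactly supported.

Since $H_{2n-1}(T^*M)=0$, the hypersurface bounds a compact domain $U$. The Liouville vector field of $\lambda+df$ is transverse to $\Sigma$. It points outwards by Stokes' theorem, so $U$ is a Liouville subdomain. If $\pi_1(M)\ne1$, either case of Corollary 4 gives a closed characteristic. If $\pi_1(M)=1$, apply Theorem 1. ∎

*Proof of Corollary 5.* The composition $H^*(M)\to \mathit{SH}^*(T^*M)\to \mathit{SH}^*(U)$ is injective by Theorem 2, and it factors through $H^*(U)$. This proves (1).

Choose a component $U_0$ with $\mathit{SH}^*(U_0)\ne0$. Both $\rho_U$ and $\rho_{U_0}$ are isomorphisms, hence so is the projection $\mathit{SH}^*(U)\to \mathit{SH}^*(U_0)$. The other components therefore have zero symplectic cohomology.

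Let $\Gamma\subset\pi_1(M)$ be the image of $\pi_1(U_0)$. Suppose it has infinite index. Lifting and doubling as above, we realize $U_0$ as a Liouville subdomain of $T^*M'$, where $M'$ is closed and connected and $U_0\to M'$ misses a point. Then $H^n(M')\to H^n(U_0)$ is zero, contrary to (1). So $\Gamma$ has finite index. By Corollary 4 it meets every conjugacy class. No proper subgroup of finite index does so, because a transitive action on a finite set with at least two elements has an element without fixed points. This proves (2).

Finally, $\rho_U$ comes from a morphism of $S^1$-complexes (see [Zh]). This morphism is a quasi-isomorphism, so it induces an isomorphism on $S^1$-equivariant symplectic cohomology. That isomorphism preserves the image of the unit, which proves (3). ∎

*Proof of Corollary 6.* By doubling, we may assume that the base is closed. Since $H^1(V;\mathbb R)=0$, the image of a symplectic embedding is a Liouville subdomain. This contradicts Corollary 5(1) in degree $n$. ∎

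## 3 Sheaves and symplectic cohomology

The results in this section are known. We state them in the conventions used later.

### 3.1 Tamarkin's category

Write $D(X)$ for the unbounded derived $\infty$-category of sheaves of $\mathbb K$-vector spaces on a manifold $X$. All functors and colimits are derived. We use the microsupport $\mathit{SS}$ of [KS]; see [RS] for unbounded complexes. A sheaf is locally constant if and only if its microsupport lies in the zero section.

The microsupport of a direct sum or product lies in the closure of the union of the microsupports. For a sequential colimit this gives
$$\mathit{SS}(\operatorname{colim}F_m)\subset\bigcap_{j}\ \overline{\bigcup_{m\ge j}\mathit{SS}(F_m)}.\tag{3.1}$$

Let $(x,t;\xi,\tau)$ be coordinates on $T^*(N\times\mathbb R)$, and let $\pi:N\times\mathbb R\to N$ be the projection. Tamarkin's category $\mathcal T(N)\subset D(N\times\mathbb R)$ is the left orthogonal of the sheaves microsupported in $\{\tau\le0\}$. It is also the image of convolution with $\mathbb K_{[0,\infty)}$ in the variable $t$. Its objects satisfy [GS]
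$$\mathit{SS}(F)\subset\{\tau\ge0\},\qquad \pi_!F=0.\tag{3.2}$$

For any $F\in D(N\times\mathbb R)$, put
$$\mathit{SS}_1(F)=\mathit{SS}(F)\cap\{\tau=1\}\subset T^*N\times\mathbb R,$$
and let $\mathit{ss}(F)$ be the closure of its projection to $T^*N$.

For $F\in D(M\times M\times\mathbb R)$ and $G\in D(M\times N\times\mathbb R)$, the composition $F\circ G$ is obtained by tensoring, integrating over the middle copy of $M$, and convolving in $t$. We use the same symbol for composition of sheaves without the factor $\mathbb R$. The unit of $\mathcal T(M\times M)$ is $\mathbf 1=\mathbb K_{\Delta\times[0,\infty)}$, where $\Delta$ is the diagonal.

### 3.2 Hamiltonian kernels and projectors

By a *Hamiltonian* we mean a smooth function on $T^*M$ which equals a constant outside a compact set. Define $X_H$ by $\iota_{X_H}d\lambda=-dH$. Let $\phi_H^s$ be its flow, and put
$$\mathcal A_H(z)=\int_0^1\big(H-\lambda(X_H)\big)(\phi_H^s(z))\,ds .$$
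For $z=(q,p)$, write $\bar z=(q,-p)$.

**Theorem 7** (Guillermou–Kashiwara–Schapira [GKS]; see also [GS]). *Each Hamiltonian $H$ has a kernel $\mathcal K_H\in\mathcal T(M\times M)$ with*
$$\mathit{SS}_1(\mathcal K_H)\subset\{(\phi_H^1(z),\bar z,\mathcal A_H(z)):z\in T^*M\}.$$
*One has $\mathcal K_0=\mathbf 1$, and $\mathcal K_{H+c}$ is the translate of $\mathcal K_H$ by $c$ in the variable $t$. For $H\le H'$ there are continuation morphisms $\mathcal K_H\to\mathcal K_{H'}$, compatible with concatenation.*

For a compact set $U$, let $\mathcal H(U)$ be the directed set of Hamiltonians $H\ge0$ which vanish near $U$. Define $Q_U$ and $P_U$ by
$$Q_U=\operatorname*{colim}_{H\in\mathcal H(U)}\mathcal K_H,\qquad P_U\longrightarrow\mathbf 1\longrightarrow Q_U\xrightarrow{+1}.\tag{3.3}$$
The colimit may be computed along any cofinal sequence. An inclusion $U\subset W$ gives a morphism $Q_W\to Q_U$ compatible with the morphisms from $\mathbf 1$.

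**Theorem 8** (Kuo [Ku], Kuo–Shende–Zhang [KSZ]). *For every $F\in\mathcal T(M)$ one has $\mathit{ss}(Q_U\circ F)\subset U$. Moreover, $\operatorname{Hom}^\ast(P_U\circ F,G)=0$ for every $G\in D(M\times\mathbb R)$ with $\mathit{ss}(G)\subset U$.*

The references use compactly supported Hamiltonians, which give the same colimit. Indeed, take increasing cut-off functions $\chi_j$ equal to $1$ on $D_j^*M$. For large $j$, the cone of $\mathcal K_{\chi_jH}\to\mathcal K_H$ has no points of $\mathit{SS}_1$ over $\{|p|<j\}$. By (3.1), $\mathcal K_H=\operatorname{colim}_j\mathcal K_{\chi_jH}$.

As for any orthogonal decomposition, the two properties in Theorem 8 determine the triangle $P_U\circ F\to F\to Q_U\circ F$. They also give
$$P_U\circ Q_U=0,\qquad Q_U\circ P_W=0\quad\text{for }U\subset W.\tag{3.4}$$
These are identities of kernels, because composing a kernel with $\mathbb K_{\{y\}\times[0,\infty)}$ gives its restriction to $M\times\{y\}\times\mathbb R$.

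### 3.3 Comparison with Floer cohomology

The *spectrum* of $H$ is the set of values of $\mathcal A_H$ at the fixed points of $\phi_H^1$. It has measure zero. Suppose that $b$ lies outside the spectrum and below the value of $H$ at infinity. Let $\mathit{HF}^*_{\le b}(H)$ be the Floer cohomology of the orbits of action at most $b$, in all free homotopy classes. It is finite-dimensional. The differential and monotone continuation maps do not decrease action.

The following is the sheaf form of Viterbo's comparison of Floer cohomology with generating functions [V4].

**Theorem 9** (Guillermou–Viterbo [GV], Kuo–Shende–Zhang [KSZ]). *For compactly supported $H$ and $b<0$ outside its spectrum, there is an isomorphism*
$$\mathit{HF}^*_{\le b}(H)\cong H^{*-n}\big(M;\mathcal K_H|_{\Delta\times\{b\}}\big),\tag{3.5}$$
*compatible with monotone continuation maps.*

In [KSZ] the sheaf side is expressed through morphisms of kernels. It agrees with (3.5) because $\Delta\times\mathbb R$ is non-characteristic for $\mathcal K_H$ over $\{t<0\}$.

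Now let $U$ be a Liouville subdomain, and let $W=D_R^*M$ contain $U$ in its interior. For $b>0$ one has
$$\mathit{SH}^*(U)\cong\varinjlim_{H\in\mathcal H(U)}\mathit{HF}^*_{\le b}(H),\tag{3.6}$$
and likewise for $W$. The limit runs over those $H$ for which the group is defined. Under these identifications, $\rho_U$ is induced by $\mathcal H(W)\subset\mathcal H(U)$. This is the construction of the restriction map by step-shaped Hamiltonians; see [V3] and [CO, §5].

**Proposition 10.** *For almost every $b>0$ there are isomorphisms*
$$\mathit{SH}^*(V)\cong H^{*-n}\big(M;Q_V|_{\Delta\times\{b\}}\big),\qquad V=U,W,$$
*under which $\rho_U$ is induced by $Q_W\to Q_U$.*

*Proof.* Choose increasing cofinal sequences with $H_m^W\le H_m^U$. Take $b>0$ outside all their spectra, and discard the terms whose value at infinity is at most $b$.

Consider finitely many of these Hamiltonians. Let $\psi(|p|)$ be a slowly increasing function which vanishes on a large compact set and equals $1$ near infinity. By adding non-negative multiples of $\psi$, we can give the Hamiltonians the same value at infinity and preserve the inequalities between them. Only constant orbits of action greater than $b$ are affected, so neither side of (3.5) changes. After subtracting the common value at infinity, Theorem 9 applies.

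Thus each finite part of the diagram of Floer groups is isomorphic to the corresponding diagram of sheaf cohomology groups. All these groups are finite, so König's lemma gives an isomorphism of the whole diagrams. Now take direct limits and use (3.6). Cohomology of the compact manifold $M$ commutes with these limits. ∎

## 4 Projectors at large action

### 4.1 The limit of a kernel

Call $F\in\mathcal T(N)$ *eventually constant* if, for some $b$, its restriction to $N\times(b,\infty)$ is pulled back from a sheaf $F_\infty\in D(N)$. Such objects are closed under cones, and $F\mapsto F_\infty$ is an exact functor. For example, $\mathbf 1_\infty=\mathbb K_\Delta$.

**Lemma 11.** *If $F\in\mathcal T(M\times M)$ and $G\in\mathcal T(M\times N)$ are eventually constant, then so is $F\circ G$, and*
$$(F\circ G)_\infty\cong F_\infty\circ G_\infty.$$

*Proof.* Choose $b$ which works for both $F$ and $G$. Since $\mathit{SS}(F)\subset\{\tau\ge0\}$, sections propagate towards decreasing $t$. That is, for $O$ open, $R\Gamma(O\times(c,\infty);F)$ is independent of $c$ [KS, §5.2]. Hence $\pi_*F\cong F_\infty$, and adjunction gives a triangle
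$$\pi^*F_\infty\longrightarrow F\longrightarrow F^\flat\xrightarrow{+1}$$
with $F^\flat$ supported in $\{t\le b\}$. We have $\pi_!F=0$ by (3.2), and $\pi_!\pi^*F_\infty=F_\infty[-1]$. Therefore
$$\pi_!F^\flat\cong F_\infty.\tag{4.1}$$
Define $G^\flat$ in the same way.

A linear change of the two real variables and the projection formula give, for arbitrary sheaves $A$ and $S$ on the appropriate products,
$$(\pi^*A)\circ S\cong\pi^*(A\circ\pi_!S),\qquad S\circ\pi^*A\cong\pi^*(\pi_!S\circ A).\tag{4.2}$$
Since $\pi_!G=0$, the first formula gives $F\circ G\cong F^\flat\circ G$. Compose $F^\flat$ with the triangle defining $G^\flat$. By (4.1) and the second formula, we obtain a triangle
$$\pi^*(F_\infty\circ G_\infty)\longrightarrow F\circ G\longrightarrow F^\flat\circ G^\flat\xrightarrow{+1}.$$
The last term is supported in $\{t\le2b\}$, which proves the lemma. ∎

We also need to control the microsupport along $\tau=0$. The following is a standard consequence of the microlocal cut-off lemma.

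**Lemma 12.** *If $F\in\mathcal T(N)$ and $\mathit{ss}(F)$ is compact, then $\mathit{SS}(F)\cap\{\tau=0\}$ lies in the zero section.*

*Proof.* The statement is local on $N$. Pull back by a diffeomorphism with bounded derivative from $\mathbb R^d$ onto a small coordinate ball. We may then assume that $N=\mathbb R^d$ and that all covectors in $\mathit{SS}(F)$ lie in the closed cone
$$A=\{|\xi|\le a\tau\}\cup\{\tau=0\}$$
for some $a>0$. Let $\gamma=\{t\ge(a+1)|x|\}$. Its polar cone is $\gamma^\circ=\{|\xi|\le(a+1)\tau\}$.

Consider convolution on $\mathbb R^{d+1}$ and the natural morphism $\mathbb K_\gamma\star F\to F$. By the cut-off results of [GS], the covectors in $\mathit{SS}(\mathbb K_\gamma\star F)$ lie in $A\cap\gamma^\circ$, and the cone of the morphism has no microsupport in $\operatorname{int}\gamma^\circ$. So this cone is microsupported in $A\setminus\operatorname{int}\gamma^\circ=\{\tau=0\}$. It belongs to $\mathcal T(N)$, and hence vanishes. Thus all covectors in $\mathit{SS}(F)$ lie in $\gamma^\circ$, where $\tau=0$ forces $\xi=0$. ∎

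### 4.2 The action bound

This is the step which uses exactness.

**Proposition 13.** *If $U$ is a Liouville subdomain, then $Q_U$ is eventually constant, and $B_U:=(Q_U)_\infty$ is locally constant on $M\times M$.*

*Proof.* The Liouville flow of $\theta=\lambda+df$ is complete. It embeds $[1,\infty)\times\partial U$ in $T^*M$, with $\theta=r\,\theta|_{\partial U}$. Put $U_a=U\cup\{1\le r\le a\}$.

For $a\ge2$, choose a smooth non-decreasing function $h:\mathbb R\to[0,\infty)$ which vanishes exactly on $(-\infty,1]$, is convex on $(-\infty,a]$, and is constant on $[a+1,\infty)$. Put
$$h_m(r)=m\,h(r-1/m).$$
Let $H_m^a$ be zero on $U$, equal to $h_m(r)$ for $1\le r\le a+2$, and constant elsewhere. For each $a$, this is an increasing cofinal sequence in $\mathcal H(U)$. We record two estimates.

Outside $U_{a+2}$ the flow is stationary, so
$$\mathcal A_{H_m^a}=m\,h(a+1)\longrightarrow\infty\quad\text{on }T^*M\setminus U_{a+2}.\tag{4.3}$$
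On $U$ the action is zero. On the collar the flow preserves $r$, and $\theta(X_{H^a_m})=rh_m'(r)$. Since $\lambda=\theta-df$, we get
$$\mathcal A_{H_m^a}(z)=h_m(r)-rh_m'(r)+f(\phi^1_{H_m^a}(z))-f(z).$$
For $1\le r\le a$, convexity gives $h_m(r)\le(r-1)h_m'(r)$. Hence
$$\mathcal A_{H_m^a}\le b_0:=\max f-\min f\quad\text{on }U_a.\tag{4.4}$$

Let $(z',\bar z,t)\in \mathit{SS}_1(Q_U)$. By (3.1) and Theorem 7, for each $a$ this point is a limit of points
$$\big(\phi^1_{H_m^a}(z_m),\ \bar z_m,\ \mathcal A_{H_m^a}(z_m)\big)$$
along a subsequence of the indices $m$.

First take $a=2$. Then (4.3) shows that $z_m\in U_4$ for large $m$. The flows preserve $U_4$, so $z,z'\in U_4$. Next take $a=5$. The corresponding points $z_m$ converge to $z\in U_4$, so they eventually lie in $U_5$. Now (4.4) gives $t\le b_0$.

Thus $\mathit{ss}(Q_U)$ is compact, and $\mathit{SS}_1(Q_U)$ is empty over $\{t>b_0\}$. By (3.2) and Lemma 12, the microsupport of $Q_U$ over $\{t>b_0\}$ lies in the zero section. So $Q_U$ is locally constant on $M\times M\times(b_0,\infty)$. ∎

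It follows that $P_U$ is eventually constant too. Put $C_U=(P_U)_\infty$. Then (3.3), (3.4) and Lemma 11 give
$$C_U\longrightarrow\mathbb K_\Delta\longrightarrow B_U\xrightarrow{+1},\qquad C_U\circ B_U=0.\tag{4.5}$$

### 4.3 Local systems

Define sheaves on $M$ by
$$\mathcal B=B_U\circ\mathbb K_M,\qquad\mathcal C=C_U\circ\mathbb K_M.$$
The sheaf $\mathcal B$ is the pushforward of a locally constant sheaf along $M\times M\to M$, so it is locally constant. By (4.5), so is $\mathcal C$.

**Lemma 14.** *For every locally constant $E\in D(M)$, of any rank,*
$$B_U\circ E\cong\mathcal B\otimes E,\qquad C_U\circ E\cong\mathcal C\otimes E.$$

*Proof.* Put $I=\mathbb K_{M\times[0,\infty)}$ and $\widetilde E=\pi^*E$. Consider the following triangle in $\mathcal T(M)$:
$$(P_U\circ I)\otimes\widetilde E\longrightarrow I\otimes\widetilde E\longrightarrow(Q_U\circ I)\otimes\widetilde E\xrightarrow{+1}.\tag{4.6}$$

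Locally, $\widetilde E$ is a direct sum of shifts of the constant sheaf. So for any $G$, the sheaf $G\otimes\widetilde E$ is locally a sum of shifts of $G$, and $\mathcal Hom(\widetilde E,G)$ is locally a product of shifts of $G$. Both have microsupport contained in $\mathit{SS}(G)$.

In particular, the third term of (4.6) has $\mathit{ss}\subset U$. If $\mathit{ss}(G)\subset U$, then Theorem 8 gives
$$\operatorname{Hom}^*\big((P_U\circ I)\otimes\widetilde E,\ G\big)=\operatorname{Hom}^*\big(P_U\circ I,\ \mathcal Hom(\widetilde E,G)\big)=0.$$
Hence (4.6) is the orthogonal decomposition of $I\otimes\widetilde E$. That is,
$$P_U\circ(I\otimes\widetilde E)\cong(P_U\circ I)\otimes\widetilde E,\qquad Q_U\circ(I\otimes\widetilde E)\cong(Q_U\circ I)\otimes\widetilde E.$$
The objects $I$ and $I\otimes\widetilde E$ are eventually constant, with limits $\mathbb K_M$ and $E$. Lemma 11 completes the proof. ∎

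### 4.4 Proof of the main theorem

Let $W=D_R^*M$ contain $U$ in its interior. Proposition 13 applies to $W$ as well.

**Proposition 15.** *Either $B_U=0$, or the morphism $B_W\to B_U$ is an isomorphism.*

*Proof.* By Lemma 14 and (4.5),
$$\mathcal C\otimes\mathcal B\cong C_U\circ\mathcal B\cong C_U\circ B_U\circ\mathbb K_M=0.$$
Since $\mathbb K$ is a field, at each point the stalk of one factor vanishes. Both factors are locally constant and $M$ is connected. Hence $\mathcal B=0$ or $\mathcal C=0$.

Let $D$ be a locally constant sheaf on $M\times M$. For $y\in M$, let $D_y$ be its restriction to $M\times\{y\}$. Base change and Lemma 14 give
$$(B_U\circ D)_y\cong\mathcal B\otimes D_y,\qquad(C_U\circ D)_y\cong\mathcal C\otimes D_y.\tag{4.7}$$

Suppose that $\mathcal B=0$. Then (4.7) gives $B_U\circ B_U=0$. But (4.5) gives $B_U\cong B_U\circ B_U$. So $B_U=0$.

Suppose that $\mathcal C=0$. Let $S$ be the cone of $Q_W\to Q_U$. Its limit $D=S_\infty$ is the cone of $B_W\to B_U$, and is locally constant. By (4.7), $C_U\circ D=0$.

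On the other hand, $S$ is a shift of the cone of $P_W\to P_U$. By (3.4), composition with $Q_U$ kills both $P_W$ and $P_U$, so $Q_U\circ S=0$. Lemma 11 gives $B_U\circ D=0$. The triangle
$$C_U\circ D\longrightarrow D\longrightarrow B_U\circ D\xrightarrow{+1}$$
now shows that $D=0$. ∎

*Proof of Theorem 2.* Take $b$ in Proposition 10 so large that $Q_U$ and $Q_W$ restrict to $B_U$ and $B_W$ at $t=b$. Then $\rho_U$ is identified with the map
$$H^{*-n}(M;B_W|_\Delta)\longrightarrow H^{*-n}(M;B_U|_\Delta).$$
By Proposition 15, either its target is zero or it is an isomorphism. ∎

## 5 Miscellanies

### 5.1 Non-exact embeddings

Exactness cannot simply be dropped. Let $M$ be the Klein bottle, the quotient of $T^2$ by $(x,y)\mapsto(x+\frac12,-y)$. The involution changes the sign of $dy$. So the graph of $dy$ descends to an embedded Lagrangian torus in $T^*M$ which covers $M$ twice. A Weinstein neighbourhood of this torus has non-zero symplectic cohomology, but it does not satisfy the conclusion of Corollary 5(2).

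In the proof, it is (4.4) that fails. If $\theta-\lambda$ is only closed, the difference of two values of $f$ is replaced by the integral of a closed form along a long Reeb trajectory, which can be unbounded. For this reason our argument leaves open the Weinstein conjecture for contact type hypersurfaces which are not weakly exact.

### 5.2 Other coefficients

Propositions 13 and 15 hold over any field, with the same proofs. We have used $\mathbb F_2$ to avoid orientation conventions in the comparison with Floer cohomology. The examples of [LS] show that the vanishing of $\mathit{SH}^*(U)$ can depend on the characteristic.

## References

[AS] A. Abbondandolo and M. Schwarz, *On the Floer homology of cotangent bundles*, Comm. Pure Appl. Math. 59 (2006).

[Ab] M. Abouzaid, *Nearby Lagrangians with vanishing Maslov class are homotopy equivalent*, Invent. Math. 189 (2012).

[AFO] P. Albers, U. Frauenfelder and A. Oancea, *Local systems on the free loop space and finiteness of the Hofer–Zehnder capacity*, Math. Ann. 367 (2017).

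[Ch] S.-F. Chiu, *Nonsqueezing property of contact balls*, Duke Math. J. 166 (2017).

[CO] K. Cieliebak and A. Oancea, *Symplectic homology and the Eilenberg–Steenrod axioms*, Algebr. Geom. Topol. 18 (2018).

[FP] U. Frauenfelder and A. Pajitnov, *Finiteness of $\pi_1$-sensitive Hofer–Zehnder capacity and equivariant loop space homology*, J. Fixed Point Theory Appl. 19 (2017).

[FSS] K. Fukaya, P. Seidel and I. Smith, *Exact Lagrangian submanifolds in simply-connected cotangent bundles*, Invent. Math. 172 (2008).

[GPS] S. Ganatra, J. Pardon and V. Shende, *Sectorial descent for wrapped Fukaya categories*, J. Amer. Math. Soc. 37 (2024).

[GKS] S. Guillermou, M. Kashiwara and P. Schapira, *Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems*, Duke Math. J. 161 (2012).

[GS] S. Guillermou and P. Schapira, *Microlocal theory of sheaves and Tamarkin's non displaceability theorem*, in Homological Mirror Symmetry and Tropical Geometry, Springer, 2014.

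[GV] S. Guillermou and C. Viterbo, *The singular support of sheaves is $\gamma$-coisotropic*, Geom. Funct. Anal. 34 (2024).

[HV] H. Hofer and C. Viterbo, *The Weinstein conjecture in cotangent bundles and related results*, Ann. Scuola Norm. Sup. Pisa 15 (1988).

[Ir] K. Irie, *Hofer–Zehnder capacity of unit disk cotangent bundles and the loop product*, J. Eur. Math. Soc. 16 (2014).

[KS] M. Kashiwara and P. Schapira, *Sheaves on Manifolds*, Springer, 1990.

[Kr] T. Kragh, *Parametrized ring-spectra and the nearby Lagrangian conjecture*, Geom. Topol. 17 (2013).

[Ku] C. Kuo, *Wrapped sheaves*, Adv. Math. 415 (2023).

[KSZ] C. Kuo, V. Shende and B. Zhang, *On the Hochschild cohomology of Tamarkin categories*, arXiv:2312.11447.

[LS] O. Lazarev and Z. Sylvan, *Prime-localized Weinstein subdomains*, Geom. Topol. 27 (2023).

[Li] Y. Li, *Aspherical Lagrangian submanifolds, Audin's conjecture and cyclic dilations*, Selecta Math. 32 (2026), 83; arXiv:2308.05086.

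[Mc] M. McLean, *Lefschetz fibrations and symplectic homology*, Geom. Topol. 13 (2009).

[Na] D. Nadler, *Microlocal branes are constructible sheaves*, Selecta Math. 15 (2009).

[RS] M. Robalo and P. Schapira, *A lemma for microlocal sheaf theory in the $\infty$-categorical setting*, Publ. RIMS 54 (2018).

[Sy] Z. Sylvan, *Orlov and Viterbo functors in partially wrapped Fukaya categories*, arXiv:1908.02317.

[Tam] D. Tamarkin, *Microlocal condition for non-displaceability*, in Algebraic and Analytic Microlocal Analysis, Springer, 2018.

[Tau] C. H. Taubes, *The Seiberg–Witten equations and the Weinstein conjecture*, Geom. Topol. 11 (2007).

[V1] C. Viterbo, *A proof of Weinstein's conjecture in $\mathbb R^{2n}$*, Ann. Inst. H. Poincaré Anal. Non Linéaire 4 (1987).

[V2] C. Viterbo, *Exact Lagrange submanifolds, periodic orbits and the cohomology of free loop spaces*, J. Differential Geom. 47 (1997).

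[V3] C. Viterbo, *Functors and computations in Floer homology with applications, I*, Geom. Funct. Anal. 9 (1999).

[V4] C. Viterbo, *Functors and computations in Floer homology with applications, II*, arXiv:1805.01316.

[We] J. Weber, *Noncontractible periodic orbits in cotangent bundles and Floer homology*, Duke Math. J. 133 (2006).

[Zh] Z. Zhou, *Symplectic fillings of asymptotically dynamically convex manifolds II: $k$-dilations*, Adv. Math. 406 (2022).
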